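# Equations in free-by-cyclic groups and 3-manifold groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the existential theory with constants is decidable in every free-by-cyclic group $F_n\rtimes\mathbb Z$. The same holds for the fundamental group of every compact orientable 3-manifold with empty or toroidal boundary that has no Nil or Sol summand. In particular, the Diophantine problem is decidable in the hydra groups and in non-geometric graph manifold groups.

Both results come from a combination theorem for acylindrical graphs of groups. We lift equations to words by canonical representatives, and prove that solution sets meet products of cyclic subgroups in computable semilinear sets.

## 1. Introduction

Let $G=F\rtimes_\varphi\mathbb Z$, where $F$ is a free group of finite rank. In this paper we give an algorithm that decides whether a finite system of equations and inequations with constants has a solution in $G$. In other words, the *existential theory* of $G$ is decidable. The case without inequations is the *Diophantine problem*. Our method also applies to 3-manifold groups.

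Makanin [Mak] solved equations in free groups. Rips and Sela [RS] reduced equations in torsion-free hyperbolic groups to that case by means of canonical representatives. Dahmani [D2] treated inequations and relatively hyperbolic groups, and Dahmani and Guirardel [DG] allowed torsion. Ciobanu and Elder [CE] then showed that canonical representatives, together with regular constraints, transfer a description of the whole solution set from words to the group.

Much less was known for free-by-cyclic groups. Their conjugacy problem is decidable [BMMV]. Systems of equations could be solved when the group is hyperbolic, has non-trivial centre [CHR], is a right-angled Artin group [DM], or is hyperbolic relative to such groups. In October 2026, Ciobanu, Gray and Levine [CGL] recorded the Diophantine problem as open for all the hydra groups, including the first one,
$$\langle a,b,t\mid tat^{-1}=ab,\ tbt^{-1}=b\rangle .$$
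They proved it undecidable in this group once abelianisation constraints are added. Without constraints, it is undecidable in some groups $F_3\rtimes F_2$ [GrL].

For 3-manifold groups the question was raised by Aschenbrenner, Friedl and Wilton [AFW2]. Hyperbolic manifolds are covered by [RS, D2], and Liang [Li] solved equations in central extensions of hyperbolic groups. The problem is undecidable in the Heisenberg group [DLS], so some manifolds must be excluded. Among non-geometric manifolds the obstacle was graph manifolds. The first hydra group is the fundamental group of one of these.

We prove the following.

**Theorem 1 (Free-by-cyclic groups).** *Let $\varphi$ be any automorphism of a free group $F$ of finite rank. Then the existential theory of $F\rtimes_\varphi\mathbb Z$ is decidable.*

**Theorem 2 (3-manifold groups).** *Let $M$ be a compact connected orientable 3-manifold with empty or toroidal boundary. If no prime summand of $M$ is a closed Nil or Sol manifold, then the existential theory of $\pi_1M$ is decidable.*

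The idea we take from [CE] is to pass a description of solutions through canonical representatives, and not just a yes-or-no answer. Here this is needed even for decidability, because solutions found in different vertex groups must be matched along infinite edge groups.

Our description records the exponents $\nu_i$ for which given unknowns can take the values $c_i^{\nu_i}$, where the $c_i$ are constants. We call a group *$\exists$-semilinear* if this set of exponents is always a computable semilinear set (Definition 2.1). The property survives gluing, so it can be carried up a hierarchy of splittings.

**Theorem 3 (Combination).** *Let $G$ act acylindrically on a tree, without inversions and with finite quotient. Suppose that*

1. *every edge stabiliser is virtually abelian;*
2. *every vertex stabiliser is finitely generated and $\exists$-semilinear, and its abelian subgroups are finitely generated.*

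*Then $G$ is $\exists$-semilinear. In particular, its existential theory is decidable.*

Acylindricity cannot be dropped, since the Heisenberg group is an HNN extension of $\mathbb Z^2$. Table 1 places the results beside earlier ones.

| Class of groups | Existential theory | Description of solutions | Source |
|---|---|---|---|
| Hyperbolic | decidable | EDT0L | [DG, CE] |
| Free-by-cyclic with centre | decidable | | [CHR] |
| Free-by-cyclic, polynomial growth | decidable | $\exists$-semilinear | Thm. 6.4 |
| Free-by-cyclic | decidable | | Thm. 1 |
| Non-geometric graph manifold | decidable | $\exists$-semilinear | Prop. 7.1 |
| 3-manifold as in Theorem 2 | decidable | | Thm. 2 |
| Heisenberg, some $F_3\rtimes F_2$ | undecidable | | [DLS, GrL] |

*Table 1. Earlier and new results.*

Our algorithms depend on the group, and we claim no complexity bounds. We do not settle the case of Sol manifolds.

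Several ingredients have precedents.

* The closest transfer theorems concern graph products [DLo] and splittings over finite groups [LS]. Our passage from an infinite alphabet to a finite one follows [DLo].
* The observation that exponents of periodic factors obey linear equations goes back to Bulitko [Bu].
* For equations with no group unknowns, $\exists$-semilinearity reduces to the knapsack-semilinearity of [FLZ].
* The splittings in Section 6 are versions of those in [Mac, AM]. Such splittings were used in [KV] to prove equational Noetherianity.

Sections 2 and 3 contain the background. Section 4 handles powers in word equations and supplies the base cases. We prove Theorem 3 in Section 5, Theorem 1 in Section 6, and Theorem 2 in Section 7.

## 2. Preliminaries – equations and exponent sets

We solve equations in a fixed finitely generated group, with constants given as words in its generators. Finite data depending only on the group may be built into an algorithm.

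A subset of $\mathbb Z^m$ is *semilinear* if it is definable in Presburger arithmetic $(\mathbb Z,+,<,0,1)$. To *compute* it is to produce a defining formula. These sets are effectively closed under Boolean operations and projections, and their emptiness is decidable.

**Definition 2.1 (System with powers).** A *system with powers* over $G$ is a finite conjunction $\Phi$ of conditions $W=1$ and $W\ne1$. Each $W$ is a product of group unknowns, their inverses, constants, and *powers* $c^\nu$. Here $c\in G$ is a constant and $\nu$ is one of the integer unknowns $\nu_1,\dots,\nu_m$.

The *exponent set* $\mathrm{Exp}(\Phi)\subseteq\mathbb Z^m$ consists of the values of the integer unknowns for which $\Phi$ has a solution in $G$. The group is *$\exists$-semilinear* if $\mathrm{Exp}(\Phi)$ is always semilinear and can be computed from $\Phi$.

Taking $m=0$ shows that such a group has decidable existential theory.

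**Example 2.2.** In $F(a,b)$, the exponent set of $Xa^{\nu_1}X^{-1}=(bab^{-1})^{\nu_2}$ is the diagonal. The Heisenberg group is not $\exists$-semilinear, since there $[a^{\nu_1},b^{\nu_2}]=[a,b]^{\nu_3}$ defines multiplication.

**Remark 2.3 (Triangular form).** By adding group unknowns, we can put every condition in one of the forms
$$XY=Z,\qquad X=c,\qquad X=c^\nu,\qquad X\neq1 .$$
We may assume that each integer unknown occurs once, and impose equalities between them afterwards. We may also use finite disjunctions, auxiliary integer unknowns and Presburger conditions on exponents. In particular, we may split into cases by the sign or residue of an exponent.

**Lemma 2.4 (Non-membership).** *Suppose that all abelian subgroups of $G$ are finitely generated, and fix a virtually abelian subgroup $A$. Then $X\notin A$ is expressible by a finite disjunction of systems with powers, with Presburger conditions on auxiliary integer unknowns.*

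*Proof.* Since $A$ is a finite union of cosets of an abelian subgroup, we may assume that $A$ is abelian. Let $\langle b_1,\dots,b_r\rangle$ be a maximal abelian subgroup containing $A$. It is its own centraliser. Hence $X\notin A$ if and only if either $[X,b_i]\ne1$ for some $i$, or $X=b_1^{\nu_1}\cdots b_r^{\nu_r}$ with $(\nu_1,\dots,\nu_r)$ outside the preimage of $A$ in $\mathbb Z^r$. ∎

We use two known transfer theorems.

**Theorem 2.5.**

1. (Dahmani [D2].) *A torsion-free group that is hyperbolic relative to finitely many finitely generated subgroups with decidable existential theories has decidable existential theory.*
2. (Diekert and Lohrey [DLo].) *A free product of finitely many groups with decidable existential theories has decidable existential theory.*

## 3. Preliminaries – words and trees

### 3.1. Twisted word equations

Let $A$ be an alphabet with an involution $a\mapsto\bar a$. Let a finite group $H$ act on $A$, commuting with the involution. Then $K=H\times\mathbb Z/2$ acts on $A^*$: the group $H$ acts letter by letter, and the second factor acts by $\overline{a_1\cdots a_l}=\bar a_l\cdots\bar a_1$.

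For finite $A$, a *twisted system* is a finite set of equations between products of letters and symbols $\kappa(X)$, where $\kappa\in K$ and $X$ is an unknown word. Each unknown may be constrained to a regular language.

**Theorem 3.1** ([DE]; see also [DG]). *There is an algorithm that, given $A$, $H$ and a twisted system, decides whether the system has a solution in $A^*$.*

Fixed points of the involution are harmless. A letter $a=\bar a$ can be replaced by a product $a'\overline{a'}$ of new letters, at the cost of a regular constraint.

The next lemma lets us reduce an infinite alphabet to one of bounded size.

**Lemma 3.2 (Retraction).** *Let a finite group $K$ act on a set $\Lambda$. Let $\chi\colon\Lambda\to M$ be a map to a finite set, and let $\Lambda_0\subseteq\Lambda$ be finite. There is a $K$-invariant set $B$ with*
$$\Lambda_0\subseteq B\subseteq\Lambda,\qquad |B|\le |K|\bigl(|\Lambda_0|+(2|M|)^{|K|}\bigr),$$
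*and a $K$-equivariant retraction $\rho\colon\Lambda\to B$ with $\chi\rho=\chi$.*

*Proof.* The *type* of $a\in\Lambda$ is its stabiliser together with the function $\kappa\mapsto\chi(\kappa a)$. There are at most $(2|M|)^{|K|}$ types. Choose a representative of each type that occurs, and let $B$ be the union of the orbits of these representatives and of the elements of $\Lambda_0$.

In every other orbit choose an element $a$. Put $\rho(\kappa a)=\kappa a'$, where $a'$ represents the type of $a$. This is well defined and preserves $\chi$. ∎

### 3.2. Trees

An action on a tree is *$k$-acylindrical* if only the identity fixes pointwise a segment with more than $k$ edges. It is *acylindrical* if this holds for some $k$. In an action without inversions, each element is either *elliptic*, fixing a vertex, or *loxodromic*, translating along an axis.

Suppose that the edges of a tree are partitioned into subtrees. Let $V$ be a set of vertices containing every vertex that lies in two of the subtrees. Join each subtree to the members of $V$ that it contains. This bipartite graph is connected, and a cycle in it would give a closed path without backtracking in the original tree. We call it the *dual tree* (compare [GL1]).

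A group preserving these data acts on the dual tree without inversions. If it had finitely many orbits of edges, it still does.

## 4. Cutting along periods

Word equations with arbitrary linear length constraints are undecidable [Ga]. The following proposition shows that lengths of powers of fixed words behave much better.

**Proposition 4.1 (Powers in word equations).** *Let $\Psi$ be a twisted system in which powers $w^\nu$ may also occur, with $w\in A^+$ and $\nu$ ranging over $\mathbb N$. The set of exponent tuples for which $\Psi$ is solvable is semilinear, and can be computed from $A$, $H$ and $\Psi$.*

*Proof.* We may assume that $\Psi$ consists of $q$ conditions of the forms
$$XY=Z,\qquad Y=\kappa(X),\qquad X=w,\qquad X=w^\nu,$$
together with constraints $\mu(X)\in M_X$, where $\mu\colon A^*\to M$ is a morphism to a finite monoid. Let $N\geq1$ be a common multiple of the lengths of the non-empty words $w$.

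A word $a_1\cdots a_l$ *has period $N$* if $a_i=a_{i+N}$ whenever both letters exist. Let $\Lambda$ be the $K$-set of non-empty words with period $N$.

**Step 1: Cutting.** Cut $x=a_1\cdots a_l$ after position $j$, for every $0<j<l$, unless
$$N\le j\le l-N\quad\text{and}\quad a_{j-N+1}\cdots a_j=a_{j+1}\cdots a_{j+N}.$$
If positions $i$ and $i+N$ lie in the same piece, there is no cut after $i$, so $a_i=a_{i+N}$. The sequence of pieces is therefore a word $\mathrm{cd}(x)\in\Lambda^*$. The map $\mathrm{cd}$ is $K$-equivariant. A word with period $N$ has at most $2N$ pieces.

Whether a cut is made depends only on the $N$ letters on either side. Thus $x$ and $xy$ have the same cuts after positions $j\le|x|-N$, and symmetrically for $y$ and $xy$. It follows that
$$\mathrm{cd}(x)=Ps,\qquad \mathrm{cd}(y)=tR,\qquad \mathrm{cd}(xy)=PrR \tag{1}$$
for some $P,R,s,t,r\in\Lambda^*$ with $|s|,|t|,|r|\le2N$. The words $st$ and $r$ spell the same word over $A$.

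**Step 2: Patterns.** A *pattern* consists of

* a $K$-set $B$, of size at most the bound in Lemma 3.2 for $|\Lambda_0|=6Nq$, and a morphism $\mu_B\colon B^*\to M$;
* words $s,t,r\in B^*$ of length at most $2N$ for each condition $XY=Z$;
* a word $u\in B^*$ of length at most $2N$ for each condition $X=w$ or $X=w^\nu$.

Up to renaming letters, there are finitely many patterns, and we can list them.

Each pattern gives a twisted system over $B$ without powers. Replace $XY=Z$ by $X=Ps$, $Y=tR$, $Z=PrR$, with new unknowns $P,R$. Replace $X=w$ and $X=w^\nu$ by $X=u$. Keep the conditions $Y=\kappa(X)$, and require $\mu_B(X)\in M_X$. Call the pattern *solvable* if this system has a solution. Theorem 3.1 decides whether it does.

A *realisation* of the pattern at an exponent tuple is a $K$-equivariant map $\eta\colon B\to\Lambda$ whose extension $B^*\to A^*$ satisfies $\mu\eta=\mu_B$ and, for the respective conditions,
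$$\eta(st)=\eta(r),\qquad\eta(u)=w,\qquad\eta(u)=w^\nu .$$

*Soundness.* Applying a realisation to a solution over $B$ gives a solution of $\Psi$.

*Completeness.* Given a solution of $\Psi$, cut the values of its unknowns. Let $\Lambda_0$ consist of the pieces occurring in the words $s,t,r$ of (1), and in the words $\mathrm{cd}(w)$ and $\mathrm{cd}(w^\nu)$. Apply Lemma 3.2 with $\chi=\mu$. We obtain a pattern that is solved by the words $\rho(\mathrm{cd}(X))$ and realised by the inclusion $B\subseteq\Lambda$.

**Step 3: Realisations.** It remains to compute the exponents at which a given pattern has a realisation. Each $\eta(b)$ is the prefix, of some length $\ell_b\ge1$, of $p_bp_bp_b\cdots$ for some $p_b\in A^N$. Fix one of the finitely many choices of the $p_b$.

For fixed $z\in B^*$ and $a\in A$, the statement "the $j$th letter of $\eta(z)$ is $a$" is a Presburger formula in $j$ and the $\ell_b$. There are similar formulas for $\kappa(\eta(b))$ and $w^\nu$. Hence all the required equalities of words, including equivariance, are Presburger conditions. Finally, $\mu(\eta(b))$ is an eventually periodic function of $\ell_b$, with computable threshold and period.

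Project away the $\ell_b$, and take the union over all choices and all solvable patterns. ∎

A *rational constraint* in a group restricts an unknown to the image of a given regular language. The next proof uses the standard passage from virtually free groups to twisted equations [DG, DE].

**Corollary 4.2 (Virtually free groups).** *In a finitely generated virtually free group $Q$, systems with powers and rational constraints have computable semilinear exponent sets.*

*Proof.* Let $Q$ act on a tree $T$ without inversions, with finite stabilisers and finite quotient. A free normal subgroup $F$ of finite index acts freely. The group $H=Q/F$ acts on the set $A$ of oriented edges of $T/F$.

Fix a vertex $o$, with image $o'$ in $T/F$. For $x\in Q$, let $h_x=xF$, and let $\lambda(x)\in A^*$ be the image of the segment $[o,xo]$. Then $x\mapsto(\lambda(x),h_x)$ is a bijection onto the pairs $(w,h)$ in which $w$ is a reduced path from $o'$ to $ho'$. For fixed $h$, these paths form a regular language.

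Put the system in triangular form and guess $h_X$ for every unknown. We have $xy=z$ exactly when $h_xh_y=h_z$ and there are words $P,U,R$ with
$$\lambda(x)=PU,\qquad h_x(\lambda(y))=\bar UR,\qquad\lambda(z)=PR .$$
Constants and inequations give regular constraints. So does a rational constraint: add a coordinate in $H$ to the states of its automaton, and apply Benois' theorem that free reduction effectively preserves regularity.

For a power $c^\nu$, split into cases by sign and by residue modulo $|H|$. This reduces us to $1\ne c\in F$ and $\nu\ge1$. Then $\lambda(c^\nu)=uw^\nu\bar u$ for computable $u,w$, and Proposition 4.1 applies. ∎

**Corollary 4.3 (Base cases).** *Let $G$ be finitely generated, with an infinite cyclic normal subgroup $\langle z\rangle$ such that $Q=G/\langle z\rangle$ is virtually free. Then $G$ is $\exists$-semilinear, even if we allow rational constraints on the images of the unknowns in $Q$. Its abelian subgroups are finitely generated.*

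*Proof.* The last assertion holds because it holds in $Q$.

Define $\epsilon\colon G\to\{\pm1\}$ by $gzg^{-1}=z^{\epsilon(g)}$. There is a subgroup $G_0=F\times\langle z\rangle$ of finite index $m$, with $F$ free. Let $p\colon G_0\to\mathbb Z$ be the projection. Choose left coset representatives $r_i$, write $gr_i=r_{g(i)}g_i$ with $g_i\in G_0$, and define the transfer
$$\delta(g)=\sum_i\epsilon(r_{g(i)})\,p(g_i).$$
Then $\delta(gh)=\delta(g)+\epsilon(g)\delta(h)$ and $\delta(z)=m$. So $(\delta\bmod m,\epsilon)$ induces a homomorphism from $Q$ to the finite group $\mathbb Z/m\rtimes\{\pm1\}$. An element $g$ is determined by its image in $Q$ and by $\delta(g)$, which can be any integer of the prescribed residue.

Guess the image of each unknown in this finite group. Each guess is a rational constraint in $Q$. Split $X\ne1$ into the cases that its image in $Q$ is non-trivial or that $\delta(X)\ne0$.

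The system now becomes a system over $Q$ together with Presburger conditions on the $\delta(X)$ and the exponents. Indeed, $\delta(c^\nu)=\nu\delta(c)$ if $\epsilon(c)=1$, and otherwise $\delta(c^\nu)$ depends only on the parity of $\nu$. Apply Corollary 4.2. ∎

## 5. Equations in acylindrical graphs of groups

In this section we prove Theorem 3. Let $G$ act $k$-acylindrically on a tree $T$ as in that theorem.

Fix a vertex $o$, and for each $g\in G$ attach a new pendant edge at $go$. The group permutes the new edges freely, so the hypotheses hold for the enlarged tree, which we still call $T$. Let $e_*$ be the pendant edge belonging to $1$. Let $\mathcal E$ be a set of representatives of the orbits of edges, with $e_*\in\mathcal E$.

For edges $f,f'$, let $[f,f']$ be the sequence of edges met by the segment between their midpoints. Let $\|g\|$ be the distance between the midpoints of $e_*$ and $ge_*$. This function is subadditive. If $c$ is elliptic, it fixes the centre of the segment from any point to its image, so
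$$\|c^n\|\le\|c\|\quad\text{for all }n. \tag{2}$$

### 5.1. Canonical representatives

In the usual normal form for a graph of groups, a change at one end can alter every later letter. Acylindricity gives us representatives in which each letter is determined locally.

**Definition 5.1 (Letters and straight words).** A *letter* is a triple $a=(e,g,e')\in\mathcal E\times G\times\mathcal E$ such that $e$ and $ge'$ are distinct edges with a common vertex $v$. Its *value*, *inverse* and *colour* are
$$\pi(a)=g,\qquad\bar a=(e',g^{-1},e),\qquad\chi(a)=(e,v,e',g^{-1}v).$$
Let $\Lambda$ be the set of letters, and extend $\pi$ to a morphism $\Lambda^*\to G$.

A word $a_1\cdots a_l$ with colours $(e_j,v_j,e_j',v_j')$ is *straight* if it is empty, or if $e_1=e_l'=e_*$ and
$$e_j'=e_{j+1},\qquad v_j'\ne v_{j+1}\qquad(1\le j<l).$$

There are finitely many colours, because $v$ is an endpoint of $e$ and $g^{-1}v$ is an endpoint of $e'$. Straightness is a regular condition on the sequence of colours.

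**Lemma 5.2.** *A non-empty straight word has non-trivial value.*

*Proof.* Put $f_0=e_*$ and $f_j=\pi(a_1\cdots a_j)e_j'$. Consecutive edges are distinct and adjacent. The condition $v_j'\ne v_{j+1}$ says that $f_{j-1}$ and $f_{j+1}$ meet $f_j$ at different endpoints. So the $f_j$ form a path without backtracking, and $\pi(a_1\cdots a_l)e_*=f_l\ne e_*$. ∎

**Proposition 5.3 (Canonical representatives).** *Put $n_0=2k+1$. There is a map $\sigma\colon G\to\Lambda^*$ with the following properties.*

1. *The word $\sigma(g)$ is straight, has length $\|g\|$, and has value $g$.*
2. *For all $g,h\in G$ there are factorisations*
$$\sigma(g)=PsU,\qquad\sigma(h)=\bar UtR,\qquad\sigma(gh)=PrR$$
*with $|s|,|t|,|r|\le n_0$ and $\pi(st)=\pi(r)$.*
3. *If $c$ is loxodromic and $n>n_0$, then $\sigma(c^n)=uw^{n-n_0}u'$, where $w$ is non-empty and*
$$|uwu'|\le(n_0+1)\|c\|,\qquad\pi(uw)=c\,\pi(u),\qquad\pi(uu')=c^{n_0}.$$

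*Proof.* The *window* of an edge $f$ in a path $[ge_*,he_*]$ is the pair $(f,J)$, where $J$ consists of the edges of that path at most $k$ places from $f$.

The group acts freely on windows. Indeed, an element preserving $(f,J)$ fixes $f$ pointwise, as there are no inversions, and therefore fixes $J$ pointwise. Either $J$ has $2k+1$ edges or it contains a translate of $e_*$. In both cases the element is trivial.

Working one orbit at a time, we can therefore choose $\gamma(f,J)\in G$ so that
$$\gamma(f,J)^{-1}f\in\mathcal E,\qquad\gamma(gf,gJ)=g\,\gamma(f,J).$$
If $f=ge_*$, then necessarily $\gamma(f,J)=g$.

Write $[e_*,ge_*]=(f_0,\dots,f_l)$, and let $\gamma_j$ be the element assigned to the window of $f_j$. Define $\sigma(g)=a_1\cdots a_l$ by
$$a_j=\bigl(\gamma_{j-1}^{-1}f_{j-1},\ \gamma_{j-1}^{-1}\gamma_j,\ \gamma_j^{-1}f_j\bigr).$$
The path does not backtrack, $\gamma_0=1$ and $\gamma_l=g$, which gives item 1. The same rule reads $\sigma(g)$ along every translate of the path, and $\overline{\sigma(g)}$ along its reverse. In particular, $\sigma(g^{-1})=\overline{\sigma(g)}$.

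For item 2, if one of $g,h,gh$ is trivial, take $s,t,r$ empty. Otherwise the pendant edges $e_*,ge_*,ghe_*$ span a tripod whose legs have $m_1,m_2,m_3\ge1$ edges. An edge on a leg has the same window in both paths through that leg, unless it is one of the $k$ edges nearest the centre. So the two words read from the tip of leg $i$ share their first $\max(0,m_i-k-1)$ letters.

These common parts give $P,U,R$. The word along legs $i$ and $j$ has length $m_i+m_j-1$, so at most $2k+1$ letters remain. Taking values gives $\pi(st)=\pi(r)$.

For item 3, let $\tau\ge1$ be the translation length of $c$. The path $[e_*,c^ne_*]$ has $m$ edges leading to the axis, $n\tau$ edges along it, and $m$ edges leaving it, with $m$ independent of $n$. The window of $f_j$ lies in the axis whenever
$$m+k\le j\le m+k+(n-n_0)\tau .$$
If $j$ and $j+\tau$ are both in this range, then $c$ carries one window to the other. Hence $f_{j+\tau}=cf_j$ and $\gamma_{j+\tau}=c\gamma_j$.

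Let $u$ consist of the first $m+k$ letters and $w$ of the next $\tau$. Then $\sigma(c^n)=uw^{n-n_0}u'$ for some $u'$, and $\pi(uw)=c\,\pi(u)$. Taking values gives $\pi(uu')=c^{n_0}$. Finally, $|uwu'|=\|c^{n_0+1}\|\le(n_0+1)\|c\|$. ∎

The algorithm will use only the existence of $\sigma$.

### 5.2. Unknowns in vertex stabilisers

View $G$ as the fundamental group of the quotient graph of groups. Its elements are represented by loops $g_0y_1g_1\cdots y_lg_l$, where the $y_j$ are edges and the $g_j$ lie in vertex groups. The edge relations are $y\,\omega_y(z)\,\bar y=\alpha_y(z)$, where $\alpha_y,\omega_y$ are the two embeddings of the edge group.

By the normal form theorem [Se, §I.5], a loop with $l>0$ that represents $1$ contains a *pinch*. This is an index $j$ with $y_{j+1}=\bar y_j$ and $g_j\in\operatorname{im}\omega_{y_j}$.

Each edge group is finitely generated and virtually abelian. Its elements are the products
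$$b_1^{\nu_1}\cdots b_r^{\nu_r}a, \tag{3}$$
where the $b_i$ are fixed and $a$ runs through a finite set. Since the vertex groups are $\exists$-semilinear, we can detect and remove pinches. By cyclic reduction we can therefore decide whether a constant is elliptic and, if it is, conjugate it into a vertex group.

**Lemma 5.4.** *Consider a system of equations over $G$ in which all powers have elliptic bases. Suppose that each group unknown ranges over a set $G_v$ or $G_v\setminus G_ex_0$, where $e\in\mathcal E$, $v$ is an endpoint of $e$, and $x_0\in G_v$. Then the exponent set is semilinear and computable.*

*Proof.* Write each unknown and each base of a power as $pxp^{-1}$, where $p$ is a known path and $x$ belongs to a vertex group of the graph of groups. Every equation becomes
$$W_0y_1W_1\cdots y_lW_l=1 .$$
The edges are known, and each $W_j$ is a product of unknowns, constants and powers in one vertex group.

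If $l>0$, this equation holds if and only if there are an index $j$ with $y_{j+1}=\bar y_j$ and an element $z$ of the edge group such that

* $W_j=\omega_{y_j}(z)$, and
* the equation obtained by replacing $y_jW_jy_{j+1}$ with $\alpha_{y_j}(z)$ holds.

Express $z$ in the form (3), with new integer unknowns, and take the disjunction over $j$ and $a$. By induction on $l$, we reach a finite disjunction of systems in which each equation lies in a single vertex group. Lemma 2.4 expresses the excluded cosets within the vertex groups.

In each of these systems, the parts belonging to different vertex groups share only integer unknowns. Compute their exponent sets, intersect them, and project away the auxiliary unknowns. ∎

### 5.3. Reduction to word equations

Proposition 5.3 separates a system into two parts. The long pieces of a solution satisfy word equations. The remaining conditions involve a bounded number of letters, and Lemma 5.4 deals with those.

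*Proof of Theorem 3.* Let $\Phi$ be a system with powers.

**Step 1: Preprocessing.** Put $\Phi$ in triangular form, with $q$ conditions. Decide which bases of powers are loxodromic. For each such power $c^\nu$, treat the values $|\nu|\le n_0$ as constants, and replace $(c,\nu)$ by $(c^{-1},-\nu)$ in the case $\nu<-n_0$. It is thus enough to compute the part of $\mathrm{Exp}(\Phi)$ in which these exponents exceed $n_0$. We restrict to that part from now on.

Using subadditivity, compute $L\ge n_0$ such that $L\ge(n_0+1)\|c\|$ for every constant or base $c$ in $\Phi$.

**Step 2: Patterns.** Let $\beta$ be the bound in Lemma 3.2 when $K=\mathbb Z/2$, $M$ is the set of colours, and $|\Lambda_0|=3Lq$.

A *pattern* $\mathbf p$ specifies an alphabet $B$ with involution, of size at most $\beta$, and a colour for each of its letters. If $b$ has colour $(e,v,e',v')$, then $\bar b$ must have colour $(e',v',e,v)$. The pattern also specifies words over $B$ of length at most $L$:

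* $s,t,r$ for each condition $XY=Z$;
* $u$ for each condition $X=c$, and for each $X=c^\nu$ with $c$ elliptic;
* $u,w,u'$, with $w$ non-empty, for each $X=c^\nu$ with $c$ loxodromic.

We can list all patterns. Each one translates $\Phi$ according to the following table, where $P,U,R$ are new unknowns for each product.

| Condition in $\Phi$ | Word condition over $B$ | Condition on $\theta\colon B^*\to G$ |
|---|---|---|
| $XY=Z$ | $X=PsU,\ Y=\bar UtR,\ Z=PrR$ | $\theta(st)=\theta(r)$ |
| $X=c$ | $X=u$ | $\theta(u)=c$ |
| $X=c^\nu$, elliptic | $X=u$ | $\theta(u)=c^\nu$ |
| $X=c^\nu$, loxodromic | $X=uw^{\nu-n_0}u'$ | $\theta(uw)=c\,\theta(u),\ \theta(uu')=c^{n_0}$ |
| $X\ne1$ | $X$ is non-empty and straight | none |

**Step 3: Solving the word conditions.** Let $E_{\mathbf p}$ be the set of exponent tuples for which the middle column has a solution in $B^*$. It is semilinear and computable by Proposition 4.1.

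**Step 4: Realising the letters.** A *realisation* is a map $\eta\colon B\to\Lambda$, preserving colours and the involution, such that $\theta=\pi\eta$ satisfies the last column. Let $E'_{\mathbf p}$ be the set of exponent tuples at which a realisation exists.

For each colour $(e,v,e',v')$, fix $g_0$ with $g_0v'=v$. The letters of this colour are the triples $(e,xg_0,e')$ with $x\in G_v$ and $xg_0e'\ne e$. The last condition excludes either nothing or one coset $G_ex_0$. Preservation of the involution amounts to the equations $\theta(b)\theta(\bar b)=1$. Hence $E'_{\mathbf p}$ is semilinear and computable by Lemma 5.4.

We claim that the required exponent set is
$$\bigcup_{\mathbf p}\,\bigl(E_{\mathbf p}\cap E'_{\mathbf p}\bigr).$$

*Soundness.* Take a solution of the word conditions and a realisation, at the same exponents. Give each unknown $X$ the value $\theta(X)$. For a product,
$$\theta(X)\theta(Y)=\theta(P)\theta(st)\theta(R)=\theta(Z).$$
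For a loxodromic power,
$$\theta(uw^{\nu-n_0}u')=c^{\nu-n_0}\theta(uu')=c^\nu .$$
Constants and elliptic powers are immediate. For an inequation, $\eta(X)$ is non-empty and straight, so $\theta(X)\ne1$ by Lemma 5.2.

*Completeness.* Take a solution of $\Phi$ and apply $\sigma$ to its values. By Proposition 5.3 and (2), there are words over $\Lambda$ of length at most $L$ for which both columns hold, with $\Lambda$ in place of $B$ and $\theta=\pi$.

Let $\Lambda_0$ be the set of letters in these short words, so that $|\Lambda_0|\le3Lq$. Lemma 3.2 gives $B$ and $\rho$. The retraction fixes the short words and preserves lengths, colours and the involution. It therefore carries our solution of the word conditions to a solution over $B$. The inclusion $B\subseteq\Lambda$ is a realisation. ∎

## 6. Equations in free-by-cyclic groups

Let $G=F\rtimes_\varphi\mathbb Z$, and let $\deg\colon G\to\mathbb Z$ be the projection. The group $G$ is torsion-free. Its abelian subgroups are cyclic-by-cyclic, and hence finitely generated.

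The automorphism $\varphi$ is *polynomially growing* if, for each $w\in F$, the cyclically reduced length of $\varphi^j(w)$ is bounded by a polynomial in $j$. This property depends only on the outer class. It passes to powers and, as finitely generated subgroups of $F$ are quasiconvex, to restrictions to invariant finitely generated subgroups. A conjugacy class is *periodic* if a positive power of $\varphi$ fixes it.

Decidability of equations is not known to pass to finite extensions. We therefore construct splittings of $G$ itself, without replacing $\varphi$ by a power. We rely on the following results. A free factor system is *proper* if it differs from $\{[F]\}$.

**Theorem 6.1.** *Let $F$ have rank at least two.*

1. ([BH], [BFH, §2.6].) *Every set of conjugacy classes is carried by a unique minimal free factor system, and chains of free factor systems have bounded length. Given a $\varphi$-invariant free factor system $\mathcal F$, there is a relative train track map $f\colon\Gamma\to\Gamma$ for $\varphi$ whose invariant filtration $\emptyset=\Gamma_0\subset\dots\subset\Gamma_m=\Gamma$ has a term realising $\mathcal F$. If $\varphi$ is polynomially growing, the transition matrix of each stratum is zero or a permutation matrix.*

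2. (The canonical JSJ tree [GL2, §§3–4].) *Suppose that $F$ is freely indecomposable relative to a finite set $\mathcal H$ of conjugacy classes. There is an $F$-tree, possibly a point, with finite quotient and infinite cyclic edge stabilisers, that is invariant under the automorphisms permuting $\mathcal H$. For each non-cyclic vertex stabiliser $F_v$, those of these automorphisms that preserve $F_v$ either have finite image in $\mathrm{Out}(F_v)$, or act by homeomorphisms on a compact surface with fundamental group $F_v$. In the second case the incident edge groups are peripheral.*

3. ([DLi, Gh], following Gautero and Lustig.) *If $\varphi$ is not polynomially growing, then $G$ is hyperbolic relative to a finite, possibly empty, family of mapping tori of polynomially growing automorphisms of free groups of finite rank.*

In the next two lemmas, $\varphi$ is polynomially growing and $F$ has rank at least two. Let $\mathcal F$ be the minimal free factor system carrying all non-trivial periodic classes. It is $\varphi$-invariant.

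**Lemma 6.2.** *If $\mathcal F$ is proper, then $G$ acts acylindrically on a tree, without inversions, with finite quotient and cyclic edge stabilisers. The vertex stabilisers are mapping tori of polynomially growing automorphisms of free groups of smaller rank.*

*Proof.* Take $f$ as in Theorem 6.1(1). Let $r$ be least such that a component $\Gamma'$ of $\Gamma_r$ has fundamental group $F$. Then $f(\Gamma')\subseteq\Gamma'$. By minimality of $r$, the $r$th stratum is not a zero stratum, so its matrix is a permutation matrix.

In the universal cover of $\Gamma'$, collapse each component of the preimage of $\Gamma_{r-1}$. We obtain an $F$-tree $T$ with finite quotient and trivial edge stabilisers. Its vertex stabilisers $F_v$ are proper free factors, possibly trivial, and $\mathcal F$ is elliptic.

A lift of $f$ induces a $\varphi$-equivariant map $T\to T$ that sends edges to edges and permutes their $F$-orbits. Since $F$ acts freely on edges, this map is bijective on edges. It is therefore an automorphism of the tree, and the action extends to $G$. Subdivide to remove inversions.

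Edge stabilisers in $G$ meet $F$ trivially, so they are cyclic. As $T/F$ is finite, the vertex stabilisers have the form $F_v\rtimes\mathbb Z$, with polynomially growing monodromy.

Suppose that $g\ne1$ fixes a segment longer than the number of $F$-orbits of oriented edges. Then $\deg g\neq 0$. Two edges of the segment, oriented along it, have the form $e$ and $we$ with $w\in F$, and such a $w$ is loxodromic. The element $wgw^{-1}g^{-1}$ lies in $F$ and fixes $we$, so it is trivial. Thus $w$ commutes with $g$, and its conjugacy class is periodic. But then $w$ is elliptic, a contradiction. ∎

**Lemma 6.3.** *If $\mathcal F=\{[F]\}$, then $G$ acts acylindrically on a tree, possibly a point, without inversions and with finite quotient. The edge stabilisers are virtually abelian, and the vertex stabilisers are as in Corollary 4.3.*

*Proof.* Since chains of free factor systems have bounded length, some finite set $\mathcal H$ of periodic classes is carried by no proper free factor system. Enlarge $\mathcal H$ to a finite $\varphi$-invariant set. Then $G$ acts on the tree of Theorem 6.1(2).

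At a surface vertex $v$, a generator of $G_v/F_v\cong\mathbb Z$ induces a mapping class. It has no pseudo-Anosov piece, because $\varphi$ is polynomially growing. By the Nielsen–Thurston classification, it preserves a family of disjoint essential two-sided curves and is periodic on the complementary pieces. Refine the tree $G$-equivariantly along these curves. This is possible because the incident edge groups are peripheral.

We now have a $G$-tree $S$ with finite quotient, in which edge stabilisers in $F$ are infinite cyclic. Every non-cyclic $F_v$ is centralised by an element $s_v\in G_v$ of non-zero degree. Taking powers, we may give all the $s_v$ the same degree $N>0$.

A non-cyclic subgroup of $F$ has trivial centraliser in $F$. So $s_v$ is unique, and $s_{gv}=gs_vg^{-1}$. If $S$ is a point, then $s_v$ is central and $G$ itself is as in Corollary 4.3. Assume that $S$ has an edge.

**First dual tree.** For a maximal cyclic subgroup $C\le F$, the edges whose $F$-stabilisers lie in $C$ form a subtree, if there are any. Indeed, a non-trivial element of $C$ fixes the segment between any two of them. A vertex in two such subtrees has non-cyclic stabiliser in $F$.

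Let $S_1$ be the dual tree whose vertices are these subgroups $C$ and the vertices $v$ with $F_v$ non-cyclic. The group $G$ acts on the vertices $C$ by conjugation. By uniqueness of roots in $F$, the element $s_v$ centralises every neighbour $C$ of $v$. We also have:

$(*)$ An element of $F$ that normalises two distinct maximal cyclic subgroups is trivial.

**Second dual tree.** Label each edge $\{v,C\}$ of $S_1$ by $s_v$. If $s_v=s_{v'}$, this element fixes the segment $[v,v']$. For an intermediate vertex $v''$ of the same kind, $s_vs_{v''}^{-1}\in F$ normalises two neighbours of $v''$. So $s_{v''}=s_v$ by $(*)$. Thus the edges with a given label form a subtree.

Let $T$ be the dual tree whose vertices are the labels $s$ and the subgroups $C$. If $s$ is adjacent to $C$, then $s$ centralises $C$.

The stabiliser of $C$ is its normaliser, an extension of $C$ by a cyclic group. In particular, the edge stabilisers are virtually abelian. The stabiliser of $s$ is its centraliser, which contains $C_F(s)\times\langle s\rangle$ with finite index. The group $C_F(s)$ is the fixed subgroup of an automorphism of $F$, so it is finitely generated [BH]. All vertex stabilisers are therefore as in Corollary 4.3.

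**Acylindricity.** A segment of $T$ with five edges contains consecutive vertices $C,s,C',s',C''$. Suppose that $g$ fixes them, and put $j=\deg g$. Applying $(*)$ to $g^Ns^{-j}$ and $g^Ns'^{-j}$ gives $g^N=s^j=s'^j$.

The non-trivial element $s^{-1}s'\in F$ centralises $C'$. It therefore lies in $C'$ and commutes with $s$. Hence $(s^{-1}s')^j=1$, so $j=0$. Then $g^N=1$, and $g=1$. ∎

**Theorem 6.4 (Polynomial growth).** *If $\varphi$ is polynomially growing, then $F\rtimes_\varphi\mathbb Z$ is $\exists$-semilinear.*

*Proof.* Induct on the rank of $F$. Corollary 4.3 covers ranks zero and one. In higher rank, apply Theorem 3 to the tree from Lemma 6.2 or Lemma 6.3. Its vertex stabilisers are $\exists$-semilinear by induction in the first case, and by Corollary 4.3 in the second. ∎

This covers all the hydra groups, whose automorphisms $a_1\mapsto a_1$, $a_i\mapsto a_ia_{i-1}$ are polynomially growing.

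*Proof of Theorem 1.* If $\varphi$ is polynomially growing, use Theorem 6.4. Otherwise, Theorems 6.1(3) and 6.4 show that the torsion-free group $G$ is hyperbolic relative to subgroups with decidable existential theories. Apply Theorem 2.5(1). ∎

## 7. Equations in 3-manifold groups

Manifolds in this section are compact, connected and orientable, with empty or toroidal boundary. We use geometrisation in the following form [AFW1, Chapter 1].

An irreducible manifold that is not Seifert fibred, hyperbolic or Sol decomposes along a non-empty family of incompressible tori and Klein bottles. Each piece is hyperbolic, or is Seifert fibred over a hyperbolic orbifold with boundary. In the universal cover, the fibres of adjacent Seifert pieces are not parallel. If all pieces are Seifert fibred, we speak of a *non-geometric graph manifold*.

**Proposition 7.1 (Graph manifolds).** *The fundamental group of a non-geometric graph manifold, or of a Seifert manifold with non-empty boundary, is $\exists$-semilinear.*

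*Proof.* In a Seifert manifold with boundary, a regular fibre generates an infinite cyclic normal subgroup with virtually free quotient. So Corollary 4.3 applies.

For a non-geometric graph manifold, consider the tree dual to the decomposition. We recall why the action is acylindrical (see [WZ]). The stabilisers of two distinct edges at a vertex intersect in the fibre subgroup of that vertex. Fibre subgroups of adjacent vertices intersect trivially. Hence only the identity fixes a segment with three edges.

Subdivide to remove the inversions coming from Klein bottles. The edge stabilisers are then $\mathbb Z^2$. The vertex stabilisers are groups of Seifert pieces, tori or Klein bottles, all covered by Corollary 4.3. Apply Theorem 3. ∎

For closed Seifert manifolds we extend Liang's theorem [Li] to inequations and non-central fibres, following the same approach. We use the lifting theorem of Dahmani and Guirardel, which also underlies the torsion case of [CE].

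**Theorem 7.2** ([DG, §9, in particular Proposition 9.10]). *Let $Q$ be hyperbolic. There are a finitely generated virtually free group $V$, an epimorphism $f\colon V\to Q$ and a rational subset $R\subseteq V$ with the following properties.*

1. *Each set $R\cap f^{-1}(x)$ is finite and can be computed from $x\in Q$.*
2. *Given finitely many equations $XYZ=1$, one can compute a finite set $D\subseteq\ker f$ such that every solution in $Q$ lifts to a tuple in $R$ for which each product $XYZ$ is conjugate to an element of $D$.*

Here $R$ consists of the elements represented by reduced local quasigeodesics in the subdivided Rips complex. The set $D$ consists of the short central triangles.

**Proposition 7.3.** *If $G$ has an infinite cyclic normal subgroup $\langle z\rangle$ with hyperbolic quotient $Q$, then the existential theory of $G$ is decidable.*

*Proof.* Write $\hat g$ for the image of $g$ in $Q$, and put
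$$\widetilde V=\{(v,g)\in V\times G\mid f(v)=\hat g\}.$$
This group has the infinite cyclic normal subgroup $\langle(1,z)\rangle$, with quotient $V$. So Corollary 4.3 applies to it.

Write a system over $G$ using conditions $XYZ=1$, $X=c$ and $X\ne1$. Translate them into finite disjunctions over $\widetilde V$ as follows.

* Replace $XYZ=1$ by $XYZ=U(d,1)U^{-1}$ for some $d\in D$, with a new unknown $U$.
* Replace $X=c$ by $X=(v,c)$ for some $v\in R\cap f^{-1}(\hat c)$.
* Replace $X\ne1$ by the alternatives that the image of $X$ in $V$ lies in $R\setminus\ker f$, or that $X=(v,1)(1,z)^\nu$ with $v\in R\cap\ker f$ and $\nu\ne0$.

The set $R\setminus\ker f$ is rational, since it differs from $R$ by a finite set and rational subsets of $V$ form a Boolean algebra. Solutions over $\widetilde V$ project to solutions over $G$. Conversely, every solution over $G$ lifts by Theorem 7.2. ∎

*Proof of Theorem 2.* By Theorem 2.5(2), we may assume that $M$ is prime. If $\pi_1M$ is virtually abelian, it is interpretable in Presburger arithmetic, and we are done. Otherwise $M$ is irreducible and $\pi_1M$ is torsion-free. As Nil and Sol are excluded, three cases remain.

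If $M$ is a closed Seifert manifold, its base orbifold is hyperbolic, and Proposition 7.3 applies.

If $M$ is a Seifert manifold with boundary or a non-geometric graph manifold, Proposition 7.1 applies.

Finally, suppose that $M$ is hyperbolic or has a hyperbolic piece. By [D1] (see also [BW]), $\pi_1M$ is hyperbolic relative to finitely many subgroups. Each is virtually abelian, or is the group of a Seifert manifold or non-geometric graph manifold with non-empty boundary. These groups have decidable existential theories by the cases above, so Theorem 2.5(1) applies. ∎
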